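\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\on}{\operatorname}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\Fq}{{\mathbb F}_q}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\cO}{{\cal O}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cS}{{\cal S}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\gm}{\mathfrak{m}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Ext}{\on{Ext}}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\SL}{\on{SL}}
\newcommand{\tr}{\on{tr}}
\newcommand{\gr}{\on{gr}}
\newcommand{\osc}{\on{osc}}
\newcommand{\ph}{\varphi}
\newcommand{\Sec}[1]{\bigskip\centerline{\scshape #1}\nopagebreak\medskip}
\newcommand{\no}[1]{\medskip\noindent #1\ }
\newcommand{\Step}[1]{\par\smallskip\noindent{\bf Step #1}.}
\newtheorem{Lm}{Lemma}
\newtheorem{Th}{Theorem}
\newtheorem{Pp}{Proposition}
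\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\begin{document}
\title{Wild metaplectic extensions are geometric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $G$ be a connected affine algebraic group over $\Fq$, $q=p^f$, not assumed reductive. We express the mod $p$ cohomology of $G(\Fq)$, in a range of degrees growing linearly with $f$, as a twisted Hochschild homology of the algebraic cochains of $G$. If $G$ has no connected \'etale central extension by $\ZZ/p\ZZ$ and $f$ is large, then every central extension of $G(\Fq)$ by a finite $p$-group comes from a unique group stack. We classify such group stacks for the loop group of a simply connected group over a local field $F$; they account for all wild metaplectic covers. As an application, for a central division algebra $D$ over $F$ the order of $H^2(\SL_1(D),\RR/\ZZ)$ is the number of $p$-power roots of unity in $F$, apart from three small values of $(q,\deg D)$. We also answer two questions of Genestier and Lysenko on the metaplectic group in characteristic two.
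\end{abstract}

\Sec{1. Introduction}

\no{1.1} In \cite{GL}, Genestier and Lysenko geometrized the Weil representation in characteristic two. The group that acts in their theory is a group stack $\hat G$. It is a central extension by $B(\ZZ/4\ZZ)$ of the Greenberg realization of $\on{Sp}_{2n}$ over the Witt vectors of length two, built from Gauss sums and the Maslov index. They asked how $\hat G$ is related to $K$-theory, and whether it is given by a crossed module (\cite{GL}, 3.3).

There is a general problem behind these questions. In residual characteristic $p$, which central extensions can be seen by sheaves? Metaplectic covers of degree prime to $p$ are geometrized by roots of line bundles \cite{GaL}. This gives nothing for the \emph{wild} covers, whose degree is a power of $p$.

We prove that wild extensions are geometric, in a unique way and in great generality. The reason is a theorem on the whole mod $p$ cohomology of $G(\Fq)$, valid for every connected affine group $G$ (Theorem~\ref{T1}). Its degree two part geometrizes central extensions (Theorem~\ref{T2}). For loop groups we get a complete classification (Theorem~\ref{T3}).

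The geometry then answers a classical question. A group stack can be studied after any extension of the finite ground field, and an unramified extension splits a division algebra. In this way we compute $H^2(\SL_1(D),\RR/\ZZ)$ (Theorem~\ref{T4}). This is the case left undetermined in the classification of central extensions of simply connected groups over non-archimedean local fields \cite{PR2, EW}. Finally, Theorems~\ref{T5} and~\ref{T6} answer the two questions above.

\no{1.2} Several of the tools are old. The comparison of characters of a torus $T$ and of $T(\Fq)$ by $p$-adic expansions goes back to Quillen \cite{Q} and to Cline, Parshall, Scott and van der Kallen \cite{CPSK}. Characters of $T(\Fq)$ are also a basic tool in \cite{PR2}. The degree one analog of Theorem~\ref{T2} is Lang's correspondence between characters and multiplicative local systems, studied for noncommutative groups in \cite{Ka}. The acyclicity of affine flag varieties used in Section~7 is close to a vanishing theorem of \cite{BS}. For recent work on representations of wild covers see \cite{KT}.

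\no{1.3} {\scshape Notation} We fix $q=p^f$ and $k=\bar\FF_q$. Algebraic groups are smooth and affine. Except in 9.2, $\cO(Y)$ is the ring of functions on the \emph{perfection} of $Y$. Passing to the perfection changes neither $\Fq$-points nor \'etale cohomology. The letter $A$ denotes a finite abelian $p$-group. Cohomology of topological groups is continuous. We write $\wp$ for the Artin--Schreier(--Witt) operator.

Section~2 recalls the classical results we use, and Section~3 states ours. The proofs occupy Sections~4--9.

\Sec{2. Classical results and motivations}

\no{2.1} For $G$ connected reductive and $\ell\ne p$, the Lang map gives an Eilenberg--Moore spectral sequence that computes $H^*(G(\Fq),\FF_\ell)$ from $H^*(BG,\FF_\ell)$ and Frobenius \cite{Q, Fr}. For $\ell=p$ and $G$ reductive, the cohomology of $G(\Fq)$ in a fixed degree agrees with algebraic cohomology for large $q$ \cite{CPSK}. This fails without reductivity: the metaplectic class in characteristic two is not the restriction of an algebraic $2$-cocycle (see 9.3). Theorem~\ref{T1} replaces both statements at $\ell=p$.

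\no{2.2} Let $F$ be a non-archimedean local field with ring of integers $O$, maximal ideal $\gm$ and residue field $\Fq$. Let $\mu(F)$ be its group of roots of unity, with $p$-part $\mu(F)_p$. Let $\bG$ be a simply connected absolutely almost simple group over $F$. There is a canonical central extension of $\bG(F)$ by $K_2(F)$, natural in $F$ \cite{BD}. The Hilbert symbol $K_2(F)\to\mu(F)$ is surjective with divisible kernel \cite{Mo}.

\begin{Pp}[\cite{Mo, Ma, PR1, De, P}]\label{PA}
If $\bG$ is isotropic, push-out gives a bijection $\Hom(\mu(F),A)\to H^2(\bG(F),A)$.
\end{Pp}

If $\bG$ is anisotropic, then $\bG(F)=\SL_1(D)$ for a central division algebra $D$ over $F$.

\begin{Pp}[\cite{PR2}]\label{PB}
Let $F$ have characteristic zero. Unless $D$ is the quaternion algebra over $\QQ_2$, the group $H^2(\SL_1(D),\RR/\ZZ)$ is a cyclic $p$-group of order at least $|\mu(F)_p|$.
\end{Pp}

Ershov and Weigel \cite{EW} bounded this order from above for $p\ge5$. They determined it when $F$ is cyclotomic, $p\ge 19$ and $\deg D$ is not a power of $p$. We know of no later general result. We use Proposition~\ref{PB} only for the last sentence of Theorem~\ref{T4}.

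\no{2.3} Put $O_r=O/\gm^r$. For split $\bG$ the extension by $K_2$ is defined over $O$ \cite{W}, so it gives central extensions of $\bG(O)$ and $\bG(O_r)$ by $K_2(O)$ and $K_2(O_r)$. For $q>5$, the group $K_2(O_r)$ is generated by symbols of units, subject only to bilinearity and the Steinberg relation \cite{vdK}. By \cite{DS}, the map $K_2(O)\to K_2(F)$ is injective, and $K_2(O_r)\cong\ZZ/2\ZZ$ when $O_r=W_2(\Fq)$ with $q$ even.

\Sec{3. Main results}

\no{3.1} {\scshape Notation} Let $R$ be a commutative $k$-algebra with an automorphism $\ph$. Its twisted Hochschild complex is the simplicial algebra $Z_j(R)=R^{\otimes (j+1)}$. The faces $d_i$ with $i<j$ multiply adjacent factors, and
$$
d_j(a_0\otimes\dots\otimes a_j)=\ph(a_j)a_0\otimes a_1\otimes\dots\otimes a_{j-1}.
$$
It is augmented to the quotient of $R$ by the ideal generated by all $\ph(a)-a$. For a cosimplicial algebra $R^\bullet$ with an automorphism, let $\cH(R^\bullet)$ be the direct sum total complex of $Z_j(R^n)$, normalized in both directions. The term $Z_j(R^n)$ has degree $n-j$.

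Let $G$ be a connected algebraic group over $\Fq$. The functions $\cO(G_k^n)$ form a cosimplicial algebra. Write $C(G)$ for its normalized complex and $H^*(G)$ for its cohomology. Pull-back by the geometric Frobenius is a $k$-linear automorphism $\ph$ of this algebra. Put $\cH(G)=\cH(\cO(G_k^\bullet))$. Restriction of functions gives a map of complexes
$$
\rho:\cH(G)\to C^*(G(\Fq),k).
$$

\begin{Def} The group $G$ is \emph{$N$-good} if $\rho$ is bijective on $H^n$ for $n\le N$ and injective on $H^{N+1}$. Equivalently, the cone of $\rho$ is acyclic in degrees $\le N$.
\end{Def}

Choose a maximal torus and a Borel subgroup $T\subset B$ over $\Fq$, and put $X=X^*(T_k)$. Then $\ph$ acts on $X$ as $q\sigma$, with $\sigma$ of finite order. Fix a $\sigma$-invariant norm on $X\otimes\RR$ such that $\|\lambda\|\ge1$ for $0\ne\lambda\in X$. For $0\neq\mu\in X[1/p]$, let $v(\mu)$ be the largest integer $i$ with $\mu\in p^iX$. Set
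$$
b=\max_\lambda\|p^{-v(\lambda)}\lambda\|,
$$
where $\lambda$ runs through the nonzero weights of $T$ on $\on{Lie}G$. If there are none, set $b=0$.

\begin{Th}\label{T1}
If $f>2b(N+1)$, then $G$ is $N$-good. Moreover, restriction from $H^n(G(\Fq),k)$ to $H^n(B(\Fq),k)$ is bijective for $n\le N$.
\end{Th}

Thus, with $H=H^*(G)$, there is a convergent spectral sequence
$$
\on{Tor}_j^{H\otimes H}(H,H)^{n+j}\ \Longrightarrow\ H^n(\cH(G)),
$$
whose abutment is $H^n(G(\Fq),k)$ for $n\le N$. The two module structures on $H$ are given by $(\on{id},\on{id})$ and $(\on{id},\ph)$. The constant $b$ does not depend on the dimension of $G$. For the Greenberg realization of $\bG(O_r)$ it depends only on the root datum.

\no{3.2} Write $\Ext(G,BA)=H^3(BG,A)$ for the group of central extensions of group stacks
$$
1\to BA\to\hat G\to G\to1 .
$$
The isomorphism classes in $\hat G(\Fq)$ form a central extension of $G(\Fq)$ by $H^1(\Fq,A)=A$. This defines a homomorphism
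$$
\tr:\Ext(G,BA)\to H^2(G(\Fq),A).
$$
Consider the condition

\smallskip
$(*)$ \quad $G_k$ has no connected central extension by $\ZZ/p\ZZ$, that is, $H^2(BG_k,\ZZ/p\ZZ)=0$.

\begin{Th}\label{T2}
Assume that $G$ satisfies $(*)$ and is $2$-good; the latter holds if $f>6b$. Then $\tr$ is bijective for every $A$.
\end{Th}

Both assumptions are needed. The double cover of $\SL_2(\FF_4)$ is not geometric. On $\Ga^2$ the cocycles $xy'$ and $x^qy'$ give different group stacks with the same trace.

\begin{Cor}\label{C1}
If $G$ satisfies $(*)$ and $f>6b$, then for every $m$ there is a canonical isomorphism $H^2(G(\Fq),A)\cong H^2(G(\FF_{q^m}),A)^{\Gal(\FF_{q^m}/\Fq)}$.
\end{Cor}

\no{3.3} Let $F$ and $\bG$ be as in 2.2. Let $L\bG$ be the loop group, an ind-scheme over $\Fq$ with $L\bG(\Fq)=\bG(F)$. In mixed characteristic it is defined using Witt vectors \cite{Z}.

\begin{Th}\label{T3}
Let $P\subset L\bG$ be a parahoric subgroup defined over $\Fq$.

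i) Restriction $\Ext(L\bG,BA)\to\Ext(P,BA)$ is bijective, and both groups are isomorphic to $\Hom(\mu(F),A)$.

ii) If $\bG$ is isotropic, then $\tr:\Ext(L\bG,BA)\to H^2(\bG(F),A)$ is bijective.

iii) Let $f$ exceed a bound that depends only on the type of $\bG$. Then this map is bijective whether or not $\bG$ is isotropic, and so is $H^2(\bG(F),A)\to H^2(P(\Fq),A)$.
\end{Th}

\begin{Th}\label{T4}
Let $D$ be a central division algebra of degree $d\ge2$ over $F$. Assume that $(q,d)$ is not $(2,2)$, $(3,2)$ or $(4,3)$. Then every central extension of $\SL_1(D)$ by $A$ comes from a unique group stack, and
$$
H^2(\SL_1(D),\RR/\ZZ)\cong\Hom(\mu(F)_p,\RR/\ZZ).
$$
The last formula also holds for $(q,d)=(3,2)$ and $(4,3)$ if $\mu(F)_p\ne1$.
\end{Th}

\no{3.4} Let $\bG$ be split, and let $G_r$ be the Greenberg realization of $\bG(O_r)$.

\begin{Th}\label{T5}
For $f$ as in Theorem~\ref{T3} iii), there is a unique isomorphism
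$$
\Hom(K_2(O_r),A)\cong\Ext(G_r,BA)
$$
under which $\tr$ becomes push-out of the Brylinski--Deligne extension.
\end{Th}

Take $\bG=\on{Sp}_{2n}$ and $O_r=W_2(\Fq)$ with $q$ even. The group stack $\hat G$ of Genestier and Lysenko is not split, since their gerb is not equivariant (\cite{GL}, 1.1 and 3.2). It is therefore \emph{the only} nonsplit extension of $G_{2,k}$ by $B(\ZZ/4\ZZ)$. It extends uniquely to the $2$-adic loop group. For large $q$ its group of $\Fq$-points is the push-out of the Brylinski--Deligne extension along $K_2(W_2(\Fq))\cong\ZZ/2\ZZ\subset\ZZ/4\ZZ$.

\begin{Th}\label{T6}
i) Every central extension of a connected algebraic group over $k$ by $B(\ZZ/p^m\ZZ)$ is the quotient stack of a crossed module $M\to E$ of algebraic groups, with $M$ connected, commutative and unipotent.

ii) A nonsplit extension of $G_{r,k}$ by $BA$ has no presentation $M\to E$ in which the image of $M$ is central in $E$.
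\end{Th}

Part ii) confirms the expectation stated in \cite{GL}, 1.1.

\no{3.5} {\scshape Comments on open problems.} We do not compute $H^2(\SL_1(D),\RR/\ZZ)$ for quaternion algebras with $q=2$, nor in the two other excluded cases when $\mu(F)_p=1$. The constant in Theorem~\ref{T1} is not claimed to be optimal. The geometric Howe correspondence in characteristic two, also proposed in \cite{GL}, is not treated here.

\Sec{4. The twisted Hochschild complex}

\no{4.1} Let $R^0=k$ and $H=H^*(R^\bullet)$, and write $\bar H=H^{>0}$. The filtration of $\cH(R^\bullet)$ by $j$ is increasing, exhaustive and bounded below. By the Eilenberg--Zilber theorem it gives a convergent spectral sequence whose first page is the twisted Hochschild complex of $H$:
\begin{equation}\label{ss}
E^1_j=H\otimes\bar H^{\otimes j},\qquad \deg(a_0\otimes\dots\otimes a_j)=\sum\deg a_i-j .
\end{equation}
In particular $\cH$ preserves quasi-isomorphisms. Applying Eilenberg--Zilber in both directions gives $\cH(R^\bullet\otimes R'^\bullet)\simeq\cH(R^\bullet)\otimes\cH(R'^\bullet)$.

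\begin{Lm}\label{Lwin}
Let $R=\bigotimes_{a\in\ZZ}S$ be the coproduct of $\ZZ$ copies of a commutative algebra $S$, and let $\ph$ be the shift. Then the augmentation $Z(R)\to S$ is a quasi-isomorphism.
\end{Lm}
\begin{proof}
Let $L$ be the simplicial line, the universal cover of $\Delta^1/\partial\Delta^1$. Then $Z_j(R)=\bigotimes_{x\in L_j}S$, with faces induced by those of $L$. The same construction for a finite segment of $L$ is an iterated two-sided bar construction. It computes $S\otimes^L_S\dots\otimes_S^LS=S$. Now pass to the union of the segments.
\end{proof}

\no{4.2} The differential $d^1$ on $1\otimes\bar H^{\otimes j}$ has a component in $\bar H\otimes\bar H^{\otimes(j-1)}$. This component is $1\pm\tau$, where $\tau$ moves the last factor to the front and applies $\ph$ to it.

\begin{Lm}\label{Linj}
If $\ph$ has no eigenvector in a $\ph$-stable graded subspace $M\subset\bar H$, then $1\pm\tau$ is injective on $M^{\otimes j}$.
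\end{Lm}
\begin{proof}
We have $\tau^j=\pm\ph^{\otimes j}$. So a nonzero $x$ in the kernel is an eigenvector of $\ph^{\otimes j}$. The smallest subspace $M'$ with $x\in M'^{\otimes j}$ is then nonzero, finite-dimensional and $\ph$-stable. It contains an eigenvector.
\end{proof}

\Sec{5. Comparison with the finite group}

\no{5.1} {\scshape Reduction to a Borel subgroup} We have $R\Gamma(G/B,\cO)=k$. Hence $H^*(G)=H^*(B)$ (\cite{CPSK}, Section~2), and so $\cH(G)\simeq\cH(B)$. The index of $B(\Fq)$ in $G(\Fq)$ is prime to $p$, so restriction to $B(\Fq)$ is injective on cohomology. Therefore, if $B$ is $N$-good, both conclusions of Theorem~\ref{T1} hold for $G$.

From now on $G=B=U\rtimes T$. For $g_i=u_it_i$, the formula
$$
a\mapsto a(u_1,{}^{t_1}u_2,{}^{t_1t_2}u_3,\dots)
$$
embeds the cosimplicial algebra $\cO(U_k^\bullet)^T$ in $\cO(B_k^\bullet)$. This is a quasi-isomorphism, since $T$ is linearly reductive. The same holds for the finite groups, since $|T(\Fq)|$ is prime to $p$. So we must study
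\begin{equation}\label{rhoU}
\cH\bigl(\cO(U_k^\bullet)^T\bigr)\to C^*(U(\Fq),k)^{T(\Fq)} .
\end{equation}

\no{5.2} {\scshape A filtration} Put $U_1=U$. Let $U_{j+1}$ be generated by $[U,U_j]$ and the $p$-th powers in $U_j$. Each $V_j=U_j/U_{j+1}$ is a vector group on which $T$ acts linearly (\cite{CGP}, B.1.18 and B.4.3). The $V_j$-torsor $U/U_{j+1}\to U/U_j$ has a $T$-equivariant section through the origin, because its base is affine and $T$ is linearly reductive.

We get a $T$-equivariant isomorphism of $\Fq$-varieties $U\cong\bigoplus V_j$. The $j$-th component of the product of $x$ and $y$ is
$$
x_j+y_j+c_j(x_{<j},y_{<j}).
$$

Let $Q_j\subset\cO(V_{j,k})$ be the span of the $p^i$-th powers of linear forms, for all $i\in\ZZ$. Put $Q=\bigoplus Q_j$. It has a basis of weight vectors that $\ph$ permutes freely. We call its elements \emph{letters}. Put $\bar Q=Q/(\ph-1)Q$, a space of dimension $f\dim U$.

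Give the elements of $Q_j$ a degree $w_j>0$, and filter $\cO(U_k^n)$ by the total degree of monomials in $Q^{\oplus n}$. This filtration is preserved by $T$, by $\ph^{\pm1}$, and by taking $p$-th powers and $p$-th roots. Choose the $w_j$ successively so that $z\circ c_j$ has degree $<w_j$ for every linear form $z$ on $V_j$. The same then holds for every $z\in Q_j$.

For a vector space $Y$ write $\cS(Y)=\on{Sym}(Y)/(y^p:y\in Y)$, a Hopf algebra with $Y$ primitive. Writing exponents in base $p$, we see that
$$
\gr\cO(U_k)=\cS(Q)
$$
as Hopf algebras. Give the functions on $U(\Fq)$ the quotient filtration. Their associated graded is a quotient of $\cS(\bar Q)$. Both have dimension $p^{f\dim U}$, so they are equal.

Write $K(Y)$ for the cosimplicial algebra $n\mapsto\cS(Y^{\oplus n})$ of cochains on $\on{Spec}\cS(Y)$. The associated graded of (\ref{rhoU}) is
$$
\rho_Q:\cH(K(Q)^T)\to K(\bar Q)^{T(\Fq)} .
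$$
Decompose $Q=Q^0\oplus Q'$ into its parts of zero and nonzero weight.

\begin{Lm}\label{Lred}
If the cone of $\rho_{Q'}$ is acyclic in degrees $\le N$, then $B$ is $N$-good.
\end{Lm}
\begin{proof}
By 4.1, $\rho_Q$ is the tensor product of $\rho_{Q^0}$ and $\rho_{Q'}$. By Lemma~\ref{Lwin}, $\rho_{Q^0}$ is a quasi-isomorphism in the simplicial direction, for each cosimplicial degree. The part of the normalized double complex with a fixed number of letters is bounded. So $\rho_{Q^0}$ is a quasi-isomorphism onto a complex in degrees $\ge0$. Hence the cone of $\rho_Q$ is acyclic in degrees $\le N$. The filtration is exhaustive and bounded below, so the same holds for the cone of (\ref{rhoU}).
\end{proof}

The cohomology of $K(Q')$ is that of a product of copies of $\alpha_p$. For $p=2$ it is polynomial on classes $\xi_z$ of degree $1$, one for each letter $z$. For $p$ odd it is exterior on the $\xi_z$ and polynomial on classes $\eta_z$ of degree $2$. The class $\xi_z$ involves $z$ once, and $\eta_z$ involves it $p$ times. The same description applies to $\bar Q'$, with $\ph$-orbits of letters in place of letters.

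Put $H'=H^*(K(Q'))^T$. It has a basis of monomials of weight zero, and $H'^1=0$.

\no{5.3} {\scshape Proof of Theorem~\ref{T1}} We may assume $b>0$. The \emph{position} of a letter of weight $\mu\ne0$ is $v(\mu)$. A letter at position $i$ has weight in $p^iX$, of norm at most $bp^i$. The operator $\ph$ adds $f$ to positions.

So $\rho_{Q'}$ is graded by the functions $\nu:\ZZ/f\ZZ\to\ZZ_{\ge0}$ that count letters according to their position modulo $f$. Put $|\nu|=\sum\nu(i)$.

\Step{1} \emph{Suppose $b|\nu|\ge(p-1)f$.} A monomial of degree $n$ in the $\xi$ and $\eta$ involves at most $pn/2$ letters. Since $H'^1=0$, an element of (\ref{ss}) has degree at least $\frac12\sum\deg a_i$. So the $\nu$-parts of both the source and the target have cohomology only in degrees
$$
n\ge|\nu|/p\ge f/2b>N+1 .
$$
The $\nu$-part of the cone is therefore acyclic in degrees $\le N$.

\Step{2} \emph{Suppose $b|\nu|<(p-1)f$.} We show that the $\nu$-part of $\rho_{Q'}$ is a quasi-isomorphism. Put
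$$
\kappa(i)=\sum_{s\ge1}\nu(i-s)p^{-s}.
$$
The sum of $\kappa$ over $\ZZ/f\ZZ$ is $|\nu|/(p-1)$. So there is an integer $i_0$ with $b\kappa(i_0)<1$. Let $Y_a$ be the span of the letters with position in $[i_0+af,\,i_0+(a+1)f)$. Then $\ph Y_a=Y_{a+1}$.

Take a monomial of weight zero in $\cS(Q'^{\oplus n})$ whose letter count is at most $\nu$. Let $i=i_0+af$. The total weight of its letters at positions $<i$ has norm at most $bp^i\kappa(i_0)<p^i$. It is also the negative of the total weight of the other letters, so it lies in $p^iX$. Hence it is zero. This holds for every $a$, so the monomial has weight zero in each $Y_a$ separately.

Thus the $\nu$-part of $Z(\cS(Q'^{\oplus n})^T)$ equals the $\nu$-part of $Z(\bigotimes_a\cS(Y_a^{\oplus n})^T)$. By Lemma~\ref{Lwin} it is a resolution of the $\nu$-part of $\cS(Y_0^{\oplus n})^T$. The double complex is bounded, so the $\nu$-part of the source of $\rho_{Q'}$ is quasi-isomorphic to that of $K(Y_0)^T$.

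\Step{3} Identify $Y_0$ with $\bar Q'$. It remains to see that a $T(\Fq)$-invariant monomial in $Y_0$ with letter count $\nu$ has weight $\mu=0$. We have $\mu\in p^{i_0}X$ and
$$
\|\mu\|\le b\sum_{s=1}^f\nu(i_0-s)p^{i_0+f-s}=b\kappa(i_0)(q-1)p^{i_0}<(q-1)p^{i_0}.
$$
Invariance means that $\mu=(\ph-1)\mu'$ for some $\mu'\in X[1/p]$. If $\mu'\neq0$, then $v(\mu')=v(\mu)\ge i_0$. This gives $\|\mu\|\ge(q-1)\|\mu'\|\ge(q-1)p^{i_0}$, a contradiction.

Lemma~\ref{Lred} and 5.1 now prove Theorem~\ref{T1}. \qed

\no{5.4} {\scshape A sharp criterion in degree two} For small fields we need a finer statement. Let $\Sigma\subset X[1/p]\setminus\{0\}$ be a set that contains the weights of $Q'$ and is stable under $p^{\pm1}$ and $\ph^{\pm1}$.

\begin{Pp}\label{Psharp}
The group $B$ is $2$-good if the following hold for all $\mu_1,\mu_2,\mu_3\in\Sigma$.

a) The character $\mu_1$ is nontrivial on $T(\Fq)$.

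b) If $\mu_1+\mu_2$ is trivial on $T(\Fq)$, then $\mu_1+\ph^a\mu_2=0$ for some $a$.

c) If $\mu_1+\mu_2+\mu_3=0=\mu_1+\ph^a\mu_2+\ph^{a'}\mu_3$, then $a=a'=0$.
\end{Pp}
\begin{proof}
\Step{1} \emph{For $n\le3$ the map $H'^n\to H^n(\cH(K(Q')^T))$ is onto.} We check that $E^2_j=0$ in (\ref{ss}) for $j\ge1$ and total degree $\le3$. The operator $\ph$ permutes the monomials of $\bar H'$ freely up to sign, so it has no eigenvector.

Call $\sum\deg a_i$ the internal degree; $d^1$ preserves it. The terms in question have
$$
(j,\ \text{internal degree})=(1,2),\ (1,3),\ (2,5),\ (3,6),\ (1,4),\ (2,4).
$$
In the first four cases $a_0=1$, and $d^1$ is injective by Lemma~\ref{Linj}.

For internal degree $4$, let $S\subset H'$ be the subalgebra generated by $H'^2$. The space $H'^2$ is spanned by products $\xi_z\xi_{z'}$ of letters with opposite weights, and such letters have the same position. So $S$ is the tensor product of the $\ph$-translates of the subalgebra supported on positions $[0,f)$. By Lemma~\ref{Lwin}, its Hochschild complex is exact for $j\geq1$.

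In internal degree $4$, the quotient of the two Hochschild complexes is $\ph-1$ acting on $H'^4/S^4$. This map is injective, because $S^4$ is spanned by monomials. The claim follows.

\Step{2} The map of Step~1 factors through $H'^n/(\ph-1)H'^n$. By Lemma~\ref{Lred} it now suffices to show that
$$
H'^n/(\ph-1)H'^n\to H^n(K(\bar Q'))^{T(\Fq)}
$$
is bijective for $n=1,2$ and injective for $n=3$. This map replaces each letter of a monomial by its orbit.

By a), no single $\xi$ or $\eta$ is invariant. This settles $n=1$. By b), every invariant product of two $\xi$'s lifts to a monomial of weight zero. In a weight zero product $\xi_z\xi_{z'}$ or $\xi_z\eta_{z'}$, the difference of the two positions is prescribed. So the lift is unique up to $\ph$. The letters of a weight zero $\xi_z\xi_{z'}$ have equal positions and opposite weights. They lie in different orbits, so the image is nonzero.

By c), a weight zero product of three $\xi$'s is also determined up to $\ph$ by the orbits of its letters. Its image could vanish only if two of its letters were $z$ and $\ph^az$ with $a\ne0$. Exchanging these two letters would contradict c).
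\end{proof}

\Sec{6. Group stacks}

\no{6.1} An affine scheme $Y$ of characteristic $p$ has $H^i(Y,A)=0$ for $i\ge2$, and
$$
H^1(Y,\ZZ/p^m\ZZ)=W_m(\cO(Y))/\wp .
$$
Let $D_A$ be the complex with terms $H^1(G^n,A)$. The spectral sequence of the simplicial scheme $G^\bullet$ gives
\begin{equation}\label{DA}
H^{n+1}(BG,A)=H^n(D_A),\qquad n\ge0 .
\end{equation}

For $n=2$ this is the classification of central extensions by $BA$ (compare \cite{Br}). Indeed, as a stack $\hat G$ is $G\times BA$. Its product is twisted by an $A$-torsor on $G^2$ whose class is a cocycle. The normalized associativity constraint is unique, since $G^3$ is connected.

Taking the Frobenius class of a torsor at each rational point gives a map of complexes $\tr:D_A\to C^*(G(\Fq),A)$. Both sides are exact functors of $A$. On $H^2$ this is the map of 3.2, and on $H^1$ it attaches a character to a central isogeny.

Write $\tr_m$ for the same map over $\FF_{q^m}$. It commutes with the Galois action. For a class $c$ defined over $\Fq$ we have
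\begin{equation}\label{res}
\tr_m(c)|_{G(\Fq)}=m\cdot\tr(c).
\end{equation}
Under $(*)$ we have $H^i(BG_k,A)=0$ for $i=1,2$. The Hochschild--Serre spectral sequence then gives
\begin{equation}\label{desc}
\Ext(G,BA)=\Ext(G_k,BA)^{\Gal(k/\Fq)}=\Ext(G_{\FF_{q^m}},BA)^{\Gal(\FF_{q^m}/\Fq)} .
\end{equation}
So Corollary~\ref{C1} follows from Theorem~\ref{T2}.

\begin{Lm}\label{Lstar}
Under $(*)$, we have $H^1(G)=0$, and $\ph$ has no eigenvector in $H^2(G)$.
\end{Lm}
\begin{proof}
If $H^1(G)=\Hom(G_k,\Ga)$ is nonzero, then $G_k$ surjects onto $\Ga$ with connected kernel. The Artin--Schreier cover pulls back to a connected cover, contrary to $(*)$.

An eigenvalue of $\ph$ lies in $k^*$, so it is a root of unity. On the $\Fq$-form of $H^2(G)$, the operator $\ph$ is the $f$-th power of the $p$-Frobenius. So an eigenvector gives a nonzero class fixed by a power of the $p$-Frobenius. The iterates of this class span a finite-dimensional $k$-space with a bijective $p$-linear operator, and such an operator has a nonzero fixed vector. By the Artin--Schreier sequence this vector comes from $H^2(BG_k,\ZZ/p\ZZ)=0$, a contradiction.
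\end{proof}

\no{6.2} {\scshape Proof of Theorem~\ref{T2}} We show that the cone of $\tr$ is acyclic in degrees $\le2$. By exactness in $A$, we may take $A=\FF_p$.

\Step{1} For $Y$ affine over $\Fq$, the space $\cO(Y)\otimes_{\FF_p}k$ is a sum of $f$ components, indexed by the embeddings $\Fq\to k$. The $p$-Frobenius of $\cO(Y)$ permutes them cyclically. Its $f$-th power acts on the component $\cO(Y_k)$ as $\ph$. Hence
$$
(\cO(Y)/\wp)\otimes_{\FF_p}k\cong\cO(Y_k)/(\ph-1)\cO(Y_k).
$$
Under this isomorphism $\tr_{\Fq/\FF_p}$ at a rational point becomes evaluation at that point. So $\tr\otimes k$ is identified with the restriction map
$$
C(G)/(\ph-1)C(G)\to C^*(G(\Fq),k).
$$

\Step{2} Let $\bar C$ be the part of $C(G)$ in positive degrees. Let $\cK\subset\cH(G)$ be the subcomplex formed by the column $j=0$ and the subspace $1\otimes\bar C$ of the column $j=1$. The differential between these is $1-\ph$. It is injective on $\bar C$, since a $\ph$-invariant function on $G_k^n$ is constant and normalized cochains vanish at the identity. Thus
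$$
\cK\simeq C(G)/(\ph-1)C(G).
$$
As $G$ is $2$-good, it remains to prove that $\cH(G)/\cK$ is acyclic in degrees $\le2$.

\Step{3} With $H=H^*(G)$, the first page for $\cH(G)/\cK$ is $\bar H\otimes\bar H$ for $j=1$, and $H\otimes\bar H^{\otimes j}$ for $j\ge2$. Since $H^1=0$, its only term of degree $\le2$ is $1\otimes H^2\otimes H^2$. The differential $d^1$ is injective on this term by Lemmas~\ref{Linj} and~\ref{Lstar}. \qed

\Sec{7. Loop groups}

\no{7.1} Let $F_m/F$ be the unramified extension of degree $m$. Choose an Iwahori subgroup $I\subset P$ defined over $\Fq$. We use the standard facts on loop groups and affine flag varieties from \cite{PaR, Z, BS}.

The ind-scheme $L\bG$ is an increasing union of connected closed affine subschemes, the preimages of unions of Schubert varieties. The transition maps on $H^1(\cdot,A)$ are surjective. So (\ref{DA}), the trace map and (\ref{res}) apply to $L\bG$, and the traces are locally constant cochains on $\bG(F)$.

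The group $P$ is the inverse limit of its Greenberg quotients $P_r$, and the image of $I$ in $P_r$ is a Borel subgroup. The nonzero weights of a maximal torus on $\on{Lie}P_r$ are $p$-power multiples of the roots of $\bG$ over the maximal unramified extension. So $b$ is bounded in terms of the type of $\bG$, independently of $P$, $r$ and $m$. Cochains on $P$ and on $P(\Fq)$ are direct limits over $r$. Hence Theorems~\ref{T1} and~\ref{T2} pass to $P$.

\begin{Lm}\label{Lacyc}
Over $k$ and over every $\FF_{q^m}$, the restriction maps
$$
H^*(BL\bG,A)\to H^*(BP,A)\to H^*(BI,A)
$$
are bijective.
\end{Lm}
\begin{proof}
We have $R\Gamma(\mathbb P^l_k,A)=A$ for all $l$, and so $R\Gamma_c(\mathbb A^l_k,A)=0$ for $l>0$. The flag variety $L\bG/I$ is a union of perfectly proper schemes. Over $k$ they are paved by affine spaces, with exactly one cell of dimension zero because $\bG$ is simply connected. So their cohomology is $A$.

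By proper base change, $L\bG^n\times L\bG/I$ has the same cohomology as $L\bG^n$. These spaces form the simplicial presentation of $L\bG\backslash(L\bG/I)=BI$. This proves the assertion for $L\bG$, and the same argument applies to $P/I$.
\end{proof}

\begin{Lm}\label{Lpar}
Each $P_r$ satisfies $(*)$.
\end{Lm}
\begin{proof}
Suppose that $P_{r,k}$ has a connected central extension by $\ZZ/p\ZZ$. It is defined over some $\FF_{q^m}$, and we may assume that $\bG$ is quasi-split over $F_m$. By Lang's theorem its trace is a nontrivial character of $P(\FF_{q^m})$. By Lemma~\ref{Lacyc} this character extends to $\bG(F_m)$. But $\bG(F_m)$ is a perfect group.
\end{proof}

\no{7.2} {\scshape Proof of Theorem~\ref{T3}}

\Step{1} Let $f>6b$. The group $\bG(F)$ acts on its contractible building. A closed alcove is a strict fundamental domain, and the stabilizers of its faces are the groups $P'(\Fq)$ for the parahorics $P'\supset I$. By Theorem~\ref{T1} and exactness in $A$, all restrictions
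$$
H^n(P'(\Fq),A)\to H^n(I(\Fq),A),\qquad n\le2,
$$
are bijective. So the rows $n\le2$ of the equivariant spectral sequence \cite{CW} are cochain complexes of a simplex with constant coefficients. Hence
$$
H^2(\bG(F),A)=H^2(P(\Fq),A)=H^2(I(\Fq),A).
$$
Together with Theorem~\ref{T2} and Lemmas~\ref{Lacyc} and~\ref{Lpar}, this proves iii).

\Step{2} Now let $f$ be arbitrary. Choose $m$ such that $fm>6b$ and $\bG$ is isotropic over $F_m$. Put $\Gamma=\Gal(F_m/F)$. By Lemma~\ref{Lacyc}, (\ref{desc}), Step~1 and Proposition~\ref{PA},
$$
\Ext(L\bG,BA)\ \overset{\tr_m}{\cong}\ H^2(\bG(F_m),A)^\Gamma\cong\Hom(\mu(F_m)_\Gamma,A).
$$
The second isomorphism uses the naturality of the Brylinski--Deligne extension and of the Hilbert symbol. Since $\Gamma$ is cyclic, the cyclic group $\mu(F_m)_\Gamma$ has the same order as $\mu(F_m)^\Gamma=\mu(F)$. This proves i).

\Step{3} Let $\bG$ be isotropic over $F$, and take $m$ prime to $p$ in Step~2. For large $a$ we have $\mu(F)_p=K_2(F)/p^a$, and likewise for $F_m$. The transfer in $K_2$ shows that $K_2(F)/p^a\to(K_2(F_m)/p^a)_\Gamma$ is bijective. By Proposition~\ref{PA}, the restriction
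$$
H^2(\bG(F_m),A)^\Gamma\to H^2(\bG(F),A)
$$
is therefore bijective. By (\ref{res}), $m\cdot\tr$ is bijective, and so is $\tr$. This proves ii). \qed

\Sec{8. Division algebras}

\no{8.1} Let $\bG(F)=\SL_1(D)$, with $D$ of degree $d$. Then $\bG(F)=I(\Fq)$ and $I=I^+\rtimes T$. Here $I^+$ is pro-unipotent, and $T$ is the norm one subtorus of
$$
T'=\on{Res}_{\FF_{q^d}/\Fq}\mathbb G_m .
$$
The torus $T'$ also acts on $I^+$, by conjugation in $D^*$. We have $X^*(T')=\ZZ^d$ and $X=\ZZ^d/\ZZ(1,\dots,1)$. On both lattices $\ph=q\sigma$ with $\sigma e_i=e_{i-1}$, the indices being taken modulo $d$. In Proposition~\ref{Psharp} we take
$$
\Sigma=\{p^a(e_i-e_j):a\in\ZZ,\ i\ne j\}.
$$
Since $\Sigma=-\Sigma$, condition b) says that elements of $\Sigma$ with the same restriction to the rational points lie in one $\ph$-orbit.

\begin{Lm}\label{Lnum}
Condition c) holds unless $(q,d)=(2,2)$. Conditions a) and b) always hold for $T'$. They hold for $T$ unless $(q,d)$ is $(3,2)$ or $(4,3)$.
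\end{Lm}
\begin{proof}
\Step{1} \emph{Condition c).} Suppose $\sum_{i=1}^3p^{n_i}\alpha_i=0$, with $\alpha_i$ roots. Roots are primitive in the root lattice, so the smallest $n_i$ occurs at least twice. If it occurs exactly twice, then a sum of two roots is $p^s$ times a root, with $s\geq1$. Comparing lengths, we get $p^s=2$, and the triple is a permutation of $(\mu,\mu,-2\mu)$. So $(n_1,n_2,n_3)$ is, up to translation and order, $(0,0,0)$ or $(0,0,1)$.

The operator $\ph$ adds $f$ to the exponent. Hence a failure of c) forces $q=2$, and one of the two triples is $(\mu,\mu,-2\mu)$. Up to a power of $\ph$ and the order of its first two entries, the other triple is
$$
(\mu,\mu,-2\ph^{-1}\mu)\qquad\text{or}\qquad(\mu,\ph\mu,-2\ph^{-1}\mu).
$$
The first has nonzero sum. The second has sum zero only if $\ph\mu=-2\mu$. This means $\sigma\mu=-\mu$, and so $d=2$.

\Step{2} \emph{The torus $T'$.} The characters of $T'(\Fq)$ form the group $\ZZ/(q^d-1)$, with $e_i\mapsto q^i$. Each $\ph$-orbit in $\Sigma$ contains exactly one element $p^a(e_i-e_0)$ with $0\le a<fd$ and $0<i<d$. Its image is $p^a(q^i-1)$.

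Write this residue with $fd$ digits in base $p$, read cyclically. It consists of a block of $fi$ digits $p-1$ starting at place $a$, and zeros elsewhere. These residues are nonzero and pairwise distinct, which proves a) and b) for $T'$. If $q=2$, then $T(\Fq)=T'(\Fq)$, so we are done in that case as well.

\Step{3} \emph{The torus $T$, with $q>2$.} For $x\in X$ put $\osc(x)=\max x_i-\min x_i$. Let $0\neq w\in X$, normalized so that $\min w_i=0$, and put $M=\osc(w)$. The vector $x=(\ph-1)w$ has coordinates $x_i=qw_{i+1}-w_i$.

There is an index with $w_{i+1}=M>w_i$, and an index with $w_{i+1}=0<w_i$. Therefore
$$
\osc(x)\ge(q-1)M+2 .
$$
A root has oscillation $2$, and $\ph-1$ preserves $v$. This proves a).

Suppose that b) fails. After applying powers of $\ph$ and $p$, we get
$$
x=r\alpha-\beta=(\ph-1)w,\qquad 0\ne w\in X,
$$
where $\alpha,\beta$ are roots and $r$ is a power of $p$ with $1\le r\le q/p$. Since $\osc(x)\le2r+2$, we have $(q-1)M\le2r\le 2q/p$. This forces $M=1$, and either $q=3$, $r=1$, or $p=2$, $r=q/2$.

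As $M=1$, the coordinates $qw_{i+1}-w_i$ lie in $\{q,q-1,0,-1\}$. So $\osc(x)=q+1$, and every coordinate of $x$ is within $1$ of the largest or of the smallest one.

If $q=3$, then $\osc(\alpha-\beta)=4$ gives $x=2\alpha$. Its coordinates are $2,-2,0,\dots,0$, and so $d=2$.

If $p=2$, then $\osc(r\alpha-\beta)=2r+1$. So $x$ or $-x$ has coordinates $r+1,-r,-1,0,\dots,0$. The coordinate $-1$ forces $r=2$, that is, $q=4$. A coordinate $0$ is then impossible, and so $d=3$.
\end{proof}

\no{8.2} {\scshape Proof of Theorem~\ref{T4}} Outside the three excluded cases, Lemma~\ref{Lnum} and Proposition~\ref{Psharp} show that all Greenberg quotients of $I$ are $2$-good. They satisfy $(*)$ by Lemma~\ref{Lpar}. Theorem~\ref{T2} and Theorem~\ref{T3} i) give
$$
H^2(\SL_1(D),A)\cong\Ext(I,BA)\cong\Hom(\mu(F),A),
$$
naturally in $A$. Passing to the limit, we get the formula with coefficients $\QQ_p/\ZZ_p$.

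The group $\SL_1(D)$ is profinite, so we may replace $\RR/\ZZ$ by $\QQ/\ZZ$. It is an extension of the cyclic group $T(\Fq)$ by a pro-$p$ group. So the prime-to-$p$ part of $H^2(\SL_1(D),\QQ/\ZZ)$ vanishes.

Now let $(q,d)$ be $(3,2)$ or $(4,3)$, and put $I'=I^+\rtimes T'$. The tori $T$ and $T'$ have the same invariants in $H^*(I^+)$. So $H^*(I')=H^*(I)$, and by Artin--Schreier $H^*(BI',A)=H^*(BI,A)$, both over $\Fq$ and over $k$. In particular $I'$ satisfies $(*)$. It is $2$-good by Lemma~\ref{Lnum}. Hence
$$
H^2(\SL_1(D),A)^{T'(\Fq)}=H^2(I'(\Fq),A)\cong\Ext(I,BA)\cong\Hom(\mu(F),A).
$$
As $|T'(\Fq)|$ is prime to $p$, the invariants are a direct summand of $H^2(\SL_1(D),\QQ_p/\ZZ_p)$. This group is a cyclic $p$-group by Proposition~\ref{PB}. If $\mu(F)_p\ne1$, the summand is nonzero, so it is the whole group. \qed

\Sec{9. $K_2$ and crossed modules}

\no{9.1} {\scshape Proof of Theorem~\ref{T5}} Here $\bG$ is split and $f>6b$; in particular $q>5$. By Theorem~\ref{T2} and Lemma~\ref{Lpar}, it suffices to prove that push-out
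$$
\Hom(K_2(O_r),A)\to H^2(\bG(O_r),A)
$$
is bijective.

\Step{1} \emph{Inflation from $\bG(O_r)$ to $\bG(O)$ is injective on $H^2$.} Let $N_s$ be the congruence subgroup of level $s$. By the five-term sequence, we must show that every continuous $\bG(O)$-invariant homomorphism $\chi:N_r\to A$ is zero.

For each root $\alpha$ there is an element $t$ of the split torus over $O$ with $\alpha(t)-1$ a unit. So $\chi$ kills the root subgroups of $N_r$. The $\bG(\Fq)$-module $N_s/N_{s+1}\cong\on{Lie}\bG(\Fq)$ is generated by its root spaces, because the coroots span the Lie algebra of the torus. Descending induction on $s$ gives $\chi=0$.

\Step{2} Let $R$ be $O$ or $O_r$, and let $E$ be a central extension of $\bG(R)$ by $A$. Fix a long root $\alpha$, and $t$ as above. Define $\tilde x_{\pm\alpha}(a)\in E$ as the commutator of lifts of $t$ and of $x_{\pm\alpha}\bigl(a/(\alpha(t)^{\pm1}-1)\bigr)$. For units $u,v$ put
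$$
\tilde w(u)=\tilde x_\alpha(u)\tilde x_{-\alpha}(-u^{-1})\tilde x_\alpha(u),\qquad
\tilde h(u)=\tilde w(u)\tilde w(-1),
$$
$$
c_E(u,v)=\tilde h(u)\tilde h(v)\tilde h(uv)^{-1}\in A .
$$
The function $c_E$ depends only on the class of $E$, and it is compatible with inflation.

In the Brylinski--Deligne extension these formulas give the symbol $\{u,v\}$. This holds over $F$ by \cite{Ma, BD}. It follows over $O$ because $K_2(O)\subset K_2(F)$, and then over $O_r$ by reduction. So the push-out $E_\theta$ along $\theta$ has $c_{E_\theta}(u,v)=\theta\{u,v\}$. Symbols generate $K_2(O_r)$, so $\theta\mapsto E_\theta$ is injective.

\Step{3} Let $E$ be any extension of $\bG(O_r)$ by $A$. By Theorem~\ref{T3} iii) and Proposition~\ref{PA}, its inflation to $\bG(O)$ is the push-out along some $\theta':K_2(F)\to A$. So $c_E(\bar u,\bar v)=\theta'\{u,v\}$ for $u,v\in O^*$.

Thus $c_E$ is bilinear and satisfies the Steinberg relation. By 2.3 it defines a homomorphism $\theta:K_2(O_r)\to A$. Symbols of units also generate $K_2(O)$ \cite{vdK}, so $E$ and $E_\theta$ have the same inflation. They are isomorphic by Step~1. \qed

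\medskip
The group $\Ext(G_{r,k},BA)$ is the increasing union of the corresponding groups over finite fields, by (\ref{desc}). For $W_2$, $p=2$ and $A=\ZZ/4\ZZ$, these groups have order two for all large $q$. Together with Lemma~\ref{Lacyc}, this gives the statements about $\hat G$ in 3.4.

\no{9.2} {\scshape Proof of Theorem~\ref{T6} i)} The idea is the classical dimension shift through a coinduced module. In this subsection $\cO$ denotes ordinary regular functions.

Put $A=\ZZ/p^m\ZZ$. By 6.1, the extension is given by a torsor $\wp^{-1}(c)$ on $G^2$, where $c\in W_m(\cO(G^2))$ is a normalized cochain. We have $dc=\wp(e)$ for a normalized $3$-cochain $e$. Then $de$ is killed by $\wp$, so it is constant, and it is zero by normalization.

Let $G$ act on $W_m(\cO(G))$ by right translations. For a finite-dimensional $G$-stable subspace $1\in L\subset\cO(G)$, put
$$
M=\{(a_0,\dots,a_{m-1})\in W_m(\cO(G)) : a_i\in L^{p^i}\}.
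$$
Here $L^s$ is the span of the products of $s$ elements of $L$. By the homogeneity of the Witt polynomials, $M$ is a subgroup. It is a connected commutative unipotent algebraic group with a $G$-action, and it contains the constants $W_m$.

Choose $L$ so large that $\tilde e(g,h)=e(\cdot,g,h)$ defines a morphism $G^2\to M$. The equation $de=0$ says that $d\tilde e=e$, where the values of $e$ are viewed as constants in $M$.

Let $\iota:W_m\to M/A$ be the homomorphism that sends $\wp(w)$ to the class of the constant $w$. Then
$$
\beta=\iota(c)-\tilde e
$$
is a $2$-cocycle with values in $M/A$. Let $E$ be the corresponding extension of $G$ by $M/A$, acting on $M$ through $G$. Then $M\to E$ is a crossed module.

Its quotient stack is $G\times BA$, with product twisted by the pull-back of the torsor $M\to M/A$ under $\beta$. Since $\tilde e$ lifts to $M$, this pull-back is $\wp^{-1}(c)$. \qed

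\no{9.3} {\scshape Proof of Theorem~\ref{T6} ii)} We first show that the abstract group $G_r(k)$ has trivial Schur multiplier. It is the union of the groups $G_r(\FF_{q^m})$, which are perfect for large $m$. The prime-to-$p$ parts of their multipliers are those of the groups $\bG(\FF_{q^m})$, and these vanish for large $m$ \cite{St}.

Consider the $p$-part. By Step~1 of 9.1, Theorem~\ref{T3} iii) and Proposition~\ref{PA}, the order of $H^2(G_r(\FF_{q^m}),\QQ_p/\ZZ_p)$ divides $|\mu(F_m)_p|$ for large $m$. This is bounded independently of $m$. So for $m$ divisible enough, every class over $\FF_{q^{mm'}}$ is the trace of a group stack defined over $\FF_{q^m}$. By (\ref{res}), it restricts to zero on $G_r(\FF_{q^m})$ once $m'$ is divisible by the bound. Hence the direct limit of the multipliers is zero.

Now let $M\to E$ present an extension of $G_{r,k}$ by $BA$, with central image. Then $E^0(k)$ is a central extension of $G_r(k)$. The latter group is perfect and has trivial multiplier. So the derived group $E'$ of $E^0$ maps bijectively onto $G_{r,k}$.

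The map $E'\to G_{r,k}$ is thus a universal homeomorphism, and it induces a bijection on $\Ext(\cdot,BA)$. The extension splits over $E'$, because $E'$ maps to the quotient stack. Hence it is split. \qed

\medskip
The same argument splits every central extension of $G_{r,k}$ by $\Ga$ after perfection. So $H^2(G_r)=0$, although $H^2(G_r(\Fq),k)$ is nonzero in the metaplectic case. This is the failure mentioned in 2.1.

\end{document}
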